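\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title[Curie--Weiss limit laws in high dimensions]{The Curie--Weiss limit laws and the tricritical point for nearest-neighbour models in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\small {\bf Abstract:} We consider nearest-neighbour ferromagnets on $\Z^d$ with an arbitrary bounded single-spin distribution. For every sufficiently large fixed $d$ we construct a smooth deformation of the Curie--Weiss free energy which governs the lattice model wherever it is convex or nearly convex. It follows that Curie--Weiss critical points of every type $k\ge2$ occur on the lattice. At such a point the magnetization has the exponents $1/(2k-2)$ and $1/(2k-1)$. On a torus with $n$ sites the total spin, divided by $n^{1-1/2k}$, converges to the law with density proportional to $\exp(-\mu x^{2k}/(2k)!)$, and we give a Berry--Esseen bound. For the Blume--Capel model we locate the tricritical point, which separates the continuous transitions from a regime in which the magnetization jumps, and we prove the tricritical exponents $1/4$ and $1/5$ and the sextic limit law. The proof iterates a Hubbard--Stratonovich transformation with bounded auxiliary fields.}
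\end{quote}

\section{Introduction and main results}

Mean-field models are studied in the hope that they describe short-range systems correctly once the dimension is large. For the Curie--Weiss models this is a precise prediction, since their critical behaviour has been classified completely. Our purpose is to prove the prediction for nearest-neighbour models, at critical points of every order.

Let $\varrho$ be a non-degenerate probability measure on an interval $[-M,M]$, and put
$$
\phi(y):=\log\int e^{yx}\,\varrho(dx),\qquad G(s):=\frac{\beta s^2}2-\phi(\beta s).
$$
The Curie--Weiss model weights $n$ independent spins of law $\varrho$ by $\exp(\beta S_n^2/2n)$, where $S_n$ is their sum. A minimum of $G$ at the origin has {\it type} $k$ and {\it strength} $\mu>0$ if $G(s)\sim\mu s^{2k}/(2k)!$ as $s\to0$. If it is the only global minimum and $k\ge2$, then $S_n/n^{1-1/2k}$ converges in distribution to the law with density proportional to $\exp(-\mu x^{2k}/(2k)!)$. This is a theorem of Ellis and Newman \cite{EN}. Eichelsbacher and L\"owe \cite{EL} obtained rates of convergence by Stein's method, also for size-dependent temperatures; see \cite{CS,SZ} as well. Their basic example of type $3$ is the three-state model at its tricritical point \cite{BEG}.

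We replace the complete graph by the torus $\Lambda=\Lambda_L=(\Z/L\Z)^d$ with $n=L^d$ sites. Let $J_{xx'}=1/(2d)$ for neighbours $x,x'$, let $J_{xx'}=0$ otherwise, and define
\begin{equation}\label{model}
P_{L,\beta,h}(d\sigma):=\frac1{Z}\exp\Bigl(\frac\beta2\,\sigma\cdot J\sigma+hS_n\Bigr)\prod_{x\in\Lambda}\varrho(d\sigma_x),\qquad S_n:=\sum_{x\in\Lambda}\sigma_x .
\end{equation}
The {\it magnetization} $m(\beta,h)$ is the right derivative in $h$ of the pressure $\lim_L n^{-1}\log Z$, and $m^*(\beta):=m(\beta,0)$. For symmetric $\varrho$ the function $m^*$ is non-decreasing by Griffiths' inequality.

Much is known about \eqref{model} at critical points of type $2$. For Ising and $\varphi^4$ spins the exponents take their mean-field values when $d>4$ \cite{Ai,AF}; see \cite{DMPS} for recent developments. Liu, Panis and Slade \cite{LPS} found non-Gaussian behaviour of the Ising model on the torus and conjectured the quartic law. Park \cite{Pa} proved that law for the weakly coupled $|\varphi|^4$ model.

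Far less is known for higher types. Gunaratnam, Krachun and Panagiotis \cite{GKP} showed that the Blume--Capel model has both continuous and discontinuous transitions, and hence at least one tricritical point. Bauerschmidt, Lohmann and Slade \cite{BLS} constructed a tricritical point of the weakly coupled $|\varphi|^6$ model on $\Z^3$ and determined its two-point function. For general $\varrho$, Biskup and Chayes \cite{BC} proved that the magnetization minimizes the mean-field free energy up to an error $O(1/d)$. This detects large jumps, but in a fixed dimension it cannot resolve a critical point. To our knowledge, the magnetization exponents and the limit law of a type $k\ge3$ have not been established for any finite-range model on $\Z^d$.

A critical point of type $k$ has codimension $k-1$, so we need a family of models. Fix polynomials $V_1,\dots,V_l$, let $\varrho_\lambda$ be the probability measure proportional to $\exp(\sum_i\lambda_iV_i)\varrho$, and let $\phi_\lambda$ be its cumulant generating function. The parameter $\zeta=(\beta,\lambda)$ ranges over a compact box $\cK\subset(0,\infty)\times\R^l$. Primes never denote derivatives in $\zeta$.

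\subsection{Results for a general class of single-spin distributions}

\begin{theorem}[effective Curie--Weiss function]\label{main}
Let $r\ge2$ be an integer. There are constants $d_0$ and $C$ such that for each $d\ge d_0$ there is a function $\phi_d(y)=\phi_d(\zeta,y)$ with
$$
\|\phi_d'-\phi_\lambda'\|_{C^r(\cK\times\R)}\le C/d
$$
and the following property. Put
$$
G_{d,h}(s):=\frac{\beta s^2}2-\phi_d(\beta s+h),\qquad \tau:=|h|+\sup_y\bigl(\beta\phi_d''(y)-1\bigr)_+ .
$$
Then for all $\zeta\in\cK$ and $|h|\le1$ the model with single-spin law $\varrho_\lambda$ satisfies
\begin{equation}\label{nearmin}
G_{d,h}\bigl(m(\beta,h)\bigr)\le\min_sG_{d,h}(s)+C\min(\tau^r,1/d).
\end{equation}
If $\varrho$ and the $V_i$ are even, then so is $\phi_d$.
\end{theorem}

We write $G_d:=G_{d,0}$. The error $1/d$ in \eqref{nearmin} is that of \cite{BC}. The new error $\tau^r$ is zero if $h=0$ and $G_d$ is convex, and it vanishes to any prescribed order as such a point is approached.

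\begin{theorem}[exponents and Berry--Esseen bounds for type $k$]\label{typek}
Let $\varrho$ and the $V_i$ be even, and assume that
\begin{equation}\label{var}
\phi''(y)<\phi''(0)\quad\text{for all }y\ne0 .
\end{equation}
Let $k\ge2$ and $\mu$ be the type and the strength of the origin at $\zeta_0=(1/\phi''(0),0)$. Assume that $\zeta\mapsto(G''(0),G^{(4)}(0),\dots,G^{(2k-2)}(0))$, with $G$ built from $\phi_\lambda$, has rank $k-1$ at $\zeta_0$. Let $\delta>0$. For every sufficiently large $d$ there are $(\beta_c,\lambda_c)=\zeta_0+O(1/d)$, $\mu_d=\mu+O(1/d)$ and $b_d=1+O(1/d)$ such that the model with single-spin law $\varrho_{\lambda_c}$ has the following properties.
\begin{enumerate}
\item We have $m^*(\beta)=0$ for $\beta\le\beta_c$. As $\beta\downarrow\beta_c$ and $h\downarrow0$,
$$
m^*(\beta)\sim\Bigl(\frac{(2k-1)!\,b_d}{\mu_d}(\beta-\beta_c)\Bigr)^{\frac1{2k-2}},\qquad
m(\beta_c,h)\sim\Bigl(\frac{(2k-1)!}{\mu_d}\,h\Bigr)^{\frac1{2k-1}}.
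$$
\item Let $\gamma\in\R$ and $\beta_n=\beta_c+\gamma n^{-(1-1/k)}$. For all large $L$,
\begin{equation}\label{BE}
\sup_{z\in\R}\Bigl|P_{L,\beta_n,0}\Bigl(\frac{S_n}{n^{1-1/2k}}\le z\Bigr)-F_\gamma(z)\Bigr|\le C_{d,\gamma}\,n^{-\frac1{2k}+\delta},
\end{equation}
where $F_\gamma$ has density proportional to $\exp\bigl(-\mu_dx^{2k}/(2k)!+b_d\gamma x^2/2\bigr)$.
\end{enumerate}
\end{theorem}

\begin{remark}
Condition \eqref{var} follows from the GHS inequality $\phi'''\le0$ on $[0,\infty)$, which is assumed in \cite{EL}. Example \ref{all} shows that the hypotheses can be met for every $k\ge2$. The point $(\beta_c,\lambda_c)$ does not depend on $L$.
\end{remark}

\subsection{Results for the Blume--Capel model}

Let $\varrho=a\delta_0+\frac{1-a}2(\delta_{-1}+\delta_1)$. The mean-field tricritical point lies at $a=2/3$.

\begin{theorem}[the tricritical point]\label{BCthm}
Let $0<a_0<2/3<a_1<1$ and $\delta>0$. For every sufficiently large $d$ there is $a_{\rm tri}=2/3+O(1/d)$ such that the following holds for all $a\in[a_0,a_1]$.
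\begin{enumerate}
\item If $a<a_{\rm tri}$, assertions (1) and (2) of Theorem \ref{typek} hold with $k=2$ and positive constants $\beta_c,\mu_d,b_d$ depending on $a$.
\item If $a=a_{\rm tri}$, they hold with $k=3$. Thus $m^*(\beta_c)=0$, the exponents are $1/4$ and $1/5$, and at $\beta_c$ the variable $S_n/n^{5/6}$ converges to the law with density proportional to $\exp(-\mu_dx^6/720)$.
\item If $a>a_{\rm tri}$, the function $m^*$ has a jump of size at least $c\,(a-a_{\rm tri})^{1/2}$, where $c>0$ depends only on $a_0$ and $a_1$.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not compute how large $d$ has to be, and we do not claim that the rate in \eqref{BE} is optimal. In part (3) of Theorem \ref{BCthm} we do not prove that $m^*$ is exactly zero up to the jump. In parts (1) and (2) we do not exclude further transitions at lower temperatures.
\end{remark}

\begin{remark}
We remove the long-wavelength part of the interaction, which creates a mass $t$, and we restore it gradually. This is the Polchinski flow \cite{Po}. Its use for bounding cumulants goes back to \cite{BK}; for its probabilistic form see \cite{BBD}. The change of variables that leaves only a loop term is that of \cite{PR,We}, and its expansion in $1/d$ is that of \cite{GY}. Two further ingredients make the flow tractable. An $\ell^1$ estimate bounds all cumulants by powers $t^{-C}$ with $C$ independent of $d$, while a loop gains $t^{d/2}$. Moreover, the auxiliary fields are truncated, and the truncation is compensated exactly in the initial measure. After the first step no large fields occur.
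\end{remark}

Section 2 contains two lemmas on Gaussian convolutions, and Section 3 the $\ell^1$ estimate. In Section 4 we introduce the bounded fields and carry out the first step of the flow. The function $\phi_d$ is constructed in Section 5. Theorems \ref{main} and \ref{typek} are proved in Section 6. Section 7 treats the examples and proves Theorem \ref{BCthm}. Two technical proofs are given in the appendix.

Throughout, $c$ and $C$ are positive constants which do not depend on $d$, on the torus or on the scale $t$. Constants $C_d$ may depend on $d$, and $o(1)$ refers to $d\to\infty$. We always assume that $d$ is large and that the tori are large in terms of $d$. A statement about all derivatives refers to the derivatives up to an order fixed in advance, on which $C$ and $d_0$ may depend.

\section{Gaussian convolutions}

We use the Euclidean distance on the torus. A {\it weight} is a non-decreasing function $\omega\ge1$ with $\omega(v+v')\le\omega(v)\omega(v')$. For a tensor $T$ with $k\ge1$ indices in $\Lambda$ let
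$$
\|T\|_\omega:=\max_i\max_{x_i}\sum_{(x_j)_{j\ne i}}|T_{x_1\dots x_k}|\;\omega\bigl(\operatorname{diam}\{x_1,\dots,x_k\}\bigr).
$$
If two tensors are contracted over one pair of indices, the norm of the result is at most the product of the norms. When $T$ depends on fields and parameters, its {\it norm} is the supremum of $\|T\|_\omega$. Its {\it entrywise norm} is the norm of the tensor $(\sup|T_{x_1\dots x_k}|)$.

Let $F_0(\xi,h,\zeta)$ be smooth with bounded derivatives, where $\xi$ ranges over $\R^\Lambda$ and $h$ over a cube in $\R^\Lambda$. Let $X$ be a centred Gaussian vector with covariance $B$, and put
$$
F_s(\xi,h,\zeta):=\log\E\exp F_0(\xi+\sqrt s\,X,h,\zeta),\qquad0\le s\le1 .
$$
We write $\nabla$ for the gradient in $(\xi,h)$, and $N_{k,l}(s)$ for the norm of $\nabla^k\partial_\zeta^lF_s$, $k\ge1$.

\begin{lemma}\label{flow}
We have $N_{1,0}(s)\le N_{1,0}(0)$. If $\|B\|_\omega N_{2,0}(0)$ is smaller than an absolute constant, then $N_{2,0}(s)\le2N_{2,0}(0)$. In general, with $I:=\|B\|_\omega\int_0^1N_{2,0}(s)\,ds$,
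$$
N_{k,l}(s)\le e^{CI}\bigl(N_{k,l}(0)+C\|B\|_\omega N_*^2\bigr).
$$
Here $N_*$ is the supremum of the $N_{k',l'}$ with $l'=l$, $k'<k$, or with $l'<l$, $k'\le k+1$. The same holds for entrywise norms.
\end{lemma}

\begin{proof}
We have $\partial_sF=\frac12\Tr(B\nabla_\xi^2F)+\frac12\nabla_\xi F\cdot B\nabla_\xi F$. Hence $T=\nabla^k\partial_\zeta^lF$ solves
\begin{equation}\label{pde}
\partial_sT=\mathcal L_sT+U,\qquad\mathcal L_s:=\tfrac12\Tr(B\nabla_\xi^2)+(B\nabla_\xi F_s)\cdot\nabla_\xi .
\end{equation}
Here $U$ is a sum of contractions $\nabla_\xi T_1\cdot B\nabla_\xi T_2$, where $T_1$ and $T_2$ are derivatives of $F$ whose orders are non-zero and add up to $(k,l)$. Let $\Xi$ be the diffusion generated by $\mathcal L$, run backwards from time $s$. It\^o's formula gives
\begin{equation}\label{FK}
T_s(\xi)=\E\,T_0(\Xi_0)+\int_0^s\E\,U_{s'}(\Xi_{s'})\,ds' .
\end{equation}
If $(k,l)=(1,0)$, then $U=0$. If $(k,l)=(2,0)$, the norm of $U$ is at most $C\|B\|_\omega N_{2,0}^2$. In general it is at most $C\|B\|_\omega(N_{2,0}N_{k,l}+N_*^2)$. We take norms in \eqref{FK} and apply Gronwall's lemma.
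\end{proof}

The second lemma compares two tori. Suppose that $F$ and $B$ are translation invariant on $\Lambda_{L'}$ and that $L$ divides $L'$. We identify fields on $\Lambda_L$ with $L$-periodic fields on $\Lambda_{L'}$. Let $\bar F_s$ be a flow on $\Lambda_L$ whose covariance $\bar B$ is the periodization of $B$, and let $\varepsilon_s$ be the supremum of $\|\nabla\bar F_s-\nabla F_s\|_\infty$ over periodic fields.

\begin{lemma}\label{compare}
If $\bar p$ is the largest entry of the periodization of $(|B_{xx'}|)$, then
$$
\varepsilon_1\le e^{CI}\Bigl(\varepsilon_0+C\sup_sN_{3,0}(s)\,\min\Bigl\{\bar p,\frac{\|B\|_\omega}{\omega(L/2)}\Bigr\}\Bigr).
$$
\end{lemma}

\begin{proof}
The restriction of $\nabla F$ to periodic fields solves the same equation as $\nabla\bar F$, up to the source term $\frac12\sum_{x,x'}(B_{xx'}-\bar B_{xx'})\partial_{\xi_x}\partial_{\xi_{x'}}\nabla F$. We have $|B_{xx'}-\bar B_{xx'}|\le\bar p$. If $|x-x'|\le L/2$, this difference is also at most $\|B\|_\omega/\omega(L/2)$. The remaining pairs contribute at most $\|B\|_\omega N_{3,0}/\omega(L/2)$. The difference of the two gradients therefore solves an equation of the form \eqref{pde}, with the generator of $\bar F$, in which $U$ is bounded by the source plus $C\|B\|_\omega N_{2,0}\,\varepsilon_s$. We conclude as before.
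\end{proof}

\section{An $\ell^1$ estimate for slowly varying fields}

Let $D:=1-J$ and $t_0:=(\log d)^{-2}$. With a small constant $\theta>0$, to be fixed in Lemma \ref{kato}, define
$$
R_t:=2\int_{t/2}^te^{-\theta D/s}\,ds,\qquad A(t):=\beta J-R_t,\qquad p(t):=(e^{-\theta D/t})_{00}.
$$
The matrix $R_t$ is positive semidefinite with row sums $t$, and its derivative $2e^{-\theta D/t}-e^{-2\theta D/t}$ is positive semidefinite as well. For each fixed $\alpha$, if $d$ is large and $L^{-4}\le t\le t_0$, then
\begin{equation}\label{gain}
p(t)\le(t/d)^\alpha\qquad\text{and}\qquad p(t)\le C_d\,(t^{d/2}+L^{-d}).
\end{equation}
Indeed, $p(t)$ is the $d$-th power of the return probability of the walk on $\Z/L\Z$ at time $s=\theta/(td)$. This probability is at most $C(s^{-1/2}+L^{-1})$, and for $s\le L^4$ it is at most $(1+cs)^{-1/4}$. Finally, $(1+c\theta/(td))^{-d/8}$ is bounded both by $e^{-c\log^2d}$ and by $Ct^\alpha$.

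The weight at scale $t$ is $\omega_t(v):=\exp\bigl((\theta tv^2)^{1/4}\bigr)$. We write $T=\cO_t(\eta)$ if $T$ and all its derivatives, in the fields and in $\zeta$, have norm at most $\eta\,t^{-C}$ for this weight. Such bounds multiply under contraction. They are preserved under composition with a map whose first derivatives are $\cO_t(1)$. If a matrix is $\cO_t(1)$ and its inverse has bounded norm, then the inverse is $\cO_t(1)$. The definition of the norm also gives the {\it trace rule}: if $Q$ is a constant matrix with entries bounded by $\eta'$, and $T=\cO_t(\eta)$ is a matrix, then
\begin{equation}\label{trace}
\nabla\Tr(QT)=\cO_t(\eta\eta').
\end{equation}

Now fix $t\le t_0$, a number $\tilde t\in[t,2t]$ and a site $x_0$. For $u\in\R^\Lambda$ put
$$
w(x):=\exp\bigl((1+\theta\tilde t\,|x-x_0|^2)^{1/4}\bigr),\qquad\|u\|:=\sum_xw(x)|u_x|,\qquad\cN(u):=t\|u\|+\|Du\|.
$$
The function $w$ differs from $\omega_{\tilde t}(|x-x_0|)$ by a factor of at most $e$. On $\R^d$ the first and second directional derivatives of $\log w$ are bounded by $C\sqrt{\theta t}$ and $C\theta t$. Therefore
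\begin{equation}\label{super}
Jw\le(1+C\theta t)\,w,\qquad Jw^2\le(1+C\theta t)\,w^2,
\end{equation}
with an absolute constant $C$. This remains true on the torus, where $w$ is a minimum over periodic images. In particular, $e^{-sD}$ has operator norm at most $e^{C\theta ts}$ for $\|\cdot\|$, and its norm for the weight $\omega_{\tilde t}$ is bounded when $s\le C/t$.

The next lemma is a discrete form of Kato's inequality \cite{Ka}.

\begin{lemma}\label{kato}
If $\theta$ is small enough, there is a constant $C_0$ with the following property. Let $\pi\in[0,\infty)^\Lambda$ be such that $q:=1+t/(4\beta)-\beta\pi\ge0$. Then for all $u$
$$
\cN(u)+\|qu\|\le C_0\,\|u-A(t)(\pi u)\|.
$$
\end{lemma}

\begin{proof}
Put $t':=t/\beta$ and $f:=(1+t')u-J(\beta\pi u)$. By \eqref{super},
$$
(1+t')\|u\|\le\|f\|+(1+C\theta t)\bigl((1+t'/4)\|u\|-\|qu\|\bigr),
$$
so that $\frac{t'}2\|u\|+\|qu\|\le\|f\|$. Since $Du=f-t'u+J((t'/4-q)u)$, we get $\cN(u)+\|qu\|\le C\|f\|$. Moreover
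$$
u-A(t)(\pi u)-f=\beta^{-1}(R_t-t)u+\beta^{-1}R_t\bigl((t'/4-q)u\bigr).
$$
As $\|e^{-sD}u-u\|\le Cs\|Du\|$ for $s\le2\theta/t$, the right hand side has norm at most $C\theta\|Du\|+Ct(t\|u\|+\|qu\|)$. This is at most $\|f\|/2$ if $\theta$ and $t_0$ are small.
\end{proof}

We call a map $\Phi:\R^\Lambda\to\R^\Lambda$ {\it covariant} if it commutes with the translations and with the reflections and permutations of the coordinates. It then sends the constant field $v$ to a constant field $f(v)$, and we call $f$ its {\it profile}. On slowly varying fields, $\Phi$ is close to the sitewise application of $f$.

\begin{lemma}\label{taylor}
Take $\tilde t=t$. Let $\Phi$ be covariant with profile $f$, and let its derivatives of orders $1$ to $4$ have norm at most $\eta$ for the weight $\omega_t(v)(1+v)^6$. If $\|y\|_\infty\le C$, then
$$
\|\Phi(y)-f(y)\|_\infty\le C\eta d\,(t+\|Dy\|_\infty).
$$
If also $\|Dy\|_\infty\le Ct$, then for all $u$
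$$
\|\nabla\Phi(y)^{T}u-f'(y)u\|\le C\eta d\,\cN(u).
$$
If $\Phi_x(y)$ is a sum, over the neighbours $x'$ of $x$, of functions of $(y_x,y_{x'})$, the factor $d$ may be replaced by $1+d\sqrt{\osc y}$ in both bounds, where $\osc y=\max y-\min y$.
\end{lemma}

The proof is given in the appendix.

\section{Bounded auxiliary fields and the first step}

We now work on a torus $\Lambda_{L'}$. Let $t_j:=(1-\kappa)^jt_0$ for $j\ge-1$, and let $j_*$ be the last index with $t_{j_*}\ge L'^{-3}/2$. The small constant $\kappa$ will be fixed in Section 5. Put
$$
A_j:=A(t_j),\qquad p_j:=p(t_j),\qquad B_j:=A_{j+1}-A_j=R_{t_j}-R_{t_{j+1}} .
$$
The matrix $B_j$ is positive semidefinite and its entries are bounded by $Ct_jp_j$. Its norm is at most $C\kappa t_j$, both for $\omega_{t_j}$ and for the weight $e^{t_jv}$, where $C$ does not depend on $\kappa$.

Fix a smooth odd function $\chi$ with bounded derivatives such that $\chi(v)=v$ on $[-1,1]$, $|\chi|<2$ and $|\chi'|\le1$. Let $\chi_j(v):=t_j\chi(v/t_j)$, applied sitewise to fields. Let $X_j$ be centred Gaussian with covariance $B_j$. The cost of truncating $X_j$ is
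$$
E_j(\sigma):=\log\E\,e^{\sigma\cdot\chi_j(X_j)}-\tfrac12\,\sigma\cdot B_j\sigma .
$$
We pay all these costs in advance, by defining
$$
W_j(h):=\log\int\exp\Bigl(\tfrac12\sigma\cdot A_j\sigma-\sum_{j\le i<j_*}E_i(\sigma)+h\cdot\sigma\Bigr)\,\varrho_\lambda^{\otimes\Lambda}(d\sigma).
$$
Then we have the exact recursion
\begin{equation}\label{rec}
W_{j+1}(h)=\log\E\exp W_j\bigl(h+\chi_j(X_j)\bigr).
\end{equation}
We write $m_j:=\nabla W_j$ for the mean spins and $y_j(h):=h+A_jm_j(h)$ for the mean local fields.

\begin{lemma}\label{cost}
For small $\kappa$, all derivatives of $E_j$ of positive order have entrywise norm at most $\exp(-p_j^{-1/4})$ on $[-M,M]^\Lambda$, for the weight $e^{\sqrt v}$.
\end{lemma}

\begin{proof}
We drop the index $j$ and apply Lemma \ref{flow} to $F_0(\xi,\sigma)=\sigma\cdot\chi_j(\xi)$, with $\|\sigma\|_\infty\le M+1$. Since $N_{2,0}(0)\le C/t$, the derivatives of $E$ have entrywise norm at most $t^{-C}$ for the weight $e^{tv}$.

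Start the diffusion of \eqref{FK} from $\xi=0$ at time $1$. The gradient of $F$ is a martingale along it, so that
$$
\nabla E(\sigma)=\E\chi_j(\Xi_0)-B\sigma,\qquad\E\,\Xi_0=B\,\E[\sigma\chi_j'(\Xi_0)].
$$
The vector $\Xi_0$ is the sum of a Gaussian vector with covariance $B$ and a drift bounded by $C\kappa t\le t/2$. A given coordinate therefore leaves $[-t,t]$ with probability at most $2e^{-ct/p}$, and it follows that $\|\nabla E\|_\infty\le Ce^{-ct/p}$. By the Landau--Kolmogorov interpolation inequality, applied in the finitely many variables concerned, every entry of $\nabla^kE$ is at most $t^{-C}e^{-ct/p}$.

The entries of diameter at most $v=p^{-1/2}$ thus contribute at most $(2v+1)^{dk}e^{\sqrt v}\,t^{-C}e^{-ct/p}$ to the norm. The others contribute at most $t^{-C}e^{\sqrt v-tv}$. By \eqref{gain}, the sum is at most $\exp(-p^{-1/4})$.
\end{proof}

Let $E:=\sum_{0\le i<j_*}E_i$, and fix a constant $b_0$ larger than the operator norm of $A_0$. Let $\phi_{\lambda,b}$ be the cumulant generating function of the normalized measure $e^{-bx^2/2}\varrho_\lambda(dx)$.

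\begin{lemma}\label{dob}
For $0\le b\le b_0$ and $h\in\R^\Lambda$, let $m(h)$ be the mean of the measure proportional to $\exp(-E(\sigma)-\frac b2\sigma\cdot\sigma+h\cdot\sigma)\varrho_\lambda^{\otimes\Lambda}$.
\begin{enumerate}
\item The map $m(h)-(\phi_{\lambda,b}'(h_x))_x$ and all its derivatives have norm at most $Cd^{-2}$ for the weight $e^{\sqrt v}$.
\item Let $L$ divide $L'$ and let $t_j\ge L^{-3}/2$. Define $\bar m$ in the same way on $\Lambda_L$, with only the costs of index $i<j$. Then for periodic $h$
$$
\|m(h)-\bar m(h)\|_\infty\le e^{-L^c}+C\sum_{j\le i<j_*}p_i .
$$
\end{enumerate}
\end{lemma}

This is a high-temperature estimate of Dobrushin type. It is proved in the appendix.

\begin{lemma}\label{mono}
The function $b\mapsto\max_y\phi_{\lambda,b}''(y)$ is non-increasing.
\end{lemma}

\begin{proof}
The variance $\phi_{\lambda,b}''(y)$ tends to $0$ as $|y|\to\infty$, locally uniformly in $b$. Let $m$ be the mean of the tilted measure. At a maximizing $y$ its third central moment vanishes, and hence
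$$
\partial_b\phi_{\lambda,b}''(y)=-\tfrac12\operatorname{Cov}\bigl((x-m)^2,x^2\bigr)=-\tfrac12\operatorname{Var}\bigl((x-m)^2\bigr)\le0 .
$$
So the right derivative of the maximum is non-positive.
\end{proof}

The first correction to mean-field theory is the Onsager term
$$
\Omega_x(y):=\frac{\beta^2}{4d}\,\phi_\lambda'''(y_x)\sum_{x'}J_{xx'}\phi_\lambda''(y_{x'}).
$$
We have to extract it, because Lemma \ref{taylor} loses a factor $d$.

\begin{prop}\label{first}
On the set of parameters with $\beta\sup\phi_\lambda''<1+t_0/(4\beta)$, the map $y_0$ is a diffeomorphism of $\R^\Lambda$ and $m_0=\cO_{t_{-1}}(1)$. As a function of $y=y_0(h)$,
$$
m_0=\phi_\lambda'(y)+\Omega(y)+\cO_{t_{-1}}(d^{-2}).
$$
\end{prop}

\begin{proof}
All norms and symbols $\cO$ refer to the scale $t_{-1}$. For $0\le s\le1$ and $0\le b\le b_0(1-s)$, replace $A_0$ by $sA_0-b$ in the definition of $W_0$. Call the resulting function $W$, and put
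$$
m:=\nabla W,\qquad\Gamma:=\nabla^2W,\qquad y:=h+sA_0m,\qquad\Pi_0:=\operatorname{diag}\bigl(\phi_{\lambda,b}''(y_x)\bigr).
$$
We say that $(s,b)$ is {\it good} if, for all $h$, the matrix $1+sA_0\Gamma$ is invertible and
$$
\|\Pi-\Pi_0\|_\omega\le1,\qquad\|\Gamma\|_\omega\le\frac K{t_0+1-s},\qquad\text{where }\Pi:=\Gamma(1+sA_0\Gamma)^{-1}.
$$
Here $K$ is a large constant depending only on $C_0$ and $M$. By Lemma \ref{dob}, the pairs with $s=0$ are good. Assume that all pairs with first coordinate at most $s$ are good.

The pair $(s,b)$ is reached from $(0,b+b_0s)$, along good pairs, by the Gaussian convolution with covariance $s(A_0+b_0)$. In Lemma \ref{flow} we have $I\le C\log(1/t_0)$, and hence $m=\cO(1)$. The lemma is used here at fixed $\beta$. The derivatives in $\beta$ are reduced to those in $h$ by $\partial_\beta W=\frac s2(\Tr(J\Gamma)+m\cdot Jm)$.

The map $h\mapsto y$ is a proper local diffeomorphism, hence a diffeomorphism. Its inverse has the Jacobian $1-sA_0\Pi$, which has bounded norm. So $m$, $\Gamma$ and $\Pi=\partial m/\partial y$ are also $\cO(1)$ as functions of $y$. The function $\Psi(y):=W(h)+\frac s2m\cdot A_0m$ has gradient $m$, and at fixed $y$ and $b$ we have $\partial_s\Psi=\frac12\Tr(A_0\Gamma)$. Therefore
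\begin{equation}\label{loop}
\partial_sm=\tfrac12\nabla_y\Tr(A_0\Gamma).
\end{equation}
The entries of $A_0$ are $O(1/d)$. By \eqref{trace} and Lemma \ref{dob} we obtain $m=\phi_{\lambda,b}'(y)+\cO(1/d)$ and $\Pi=\Pi_0+\cO(1/d)$. In particular $\|\Pi-\Pi_0\|_\omega=o(t_0)$.

We apply Lemma \ref{kato} with $\pi=s\phi_{\lambda,b}''(y)$. By Lemma \ref{mono} we have $q\ge1-s$, and so
$$
(t_0+1-s)\|u\|\le2C_0\|(1-sA_0\Pi)u\|.
$$
The matrix $\Gamma=\Pi(1-sA_0\Pi)^{-1}$ is symmetric. Applying it to the unit vector at $x_0$, we find $\|\Gamma\|_\omega\le K/(2(t_0+1-s))$. Thus both inequalities in the definition of a good pair hold with room to spare. On a fixed torus $m$ and $\Gamma$ are continuous in $(s,b)$, uniformly in $h$. Hence all pairs are good.

Now take $b=0$, and insert $\Gamma=\Pi+s\Pi A_0\Pi+s^2\Pi A_0\Pi A_0\Gamma$ in \eqref{loop}. By \eqref{trace} and \eqref{gain} we may replace each $A_0$ by $\beta J$, and then each $\Pi$ by $\Pi_0$, with an error $\cO(d^{-2})$. Since $\Tr(J\Pi_0)=0$,
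$$
\partial_sm=\tfrac12s\beta^2\,\nabla\Tr(J\Pi_0J\Pi_0)+\tfrac12s^2\beta^3\,\nabla\Tr(J\Pi_0J\Pi_0J\Gamma)+\cO(d^{-2}).
$$
The first term integrates to $\Omega$. The second trace equals
$$
\sum J_{x_1x_2}J_{x_2x_3}J_{x_3x_4}\,\phi_\lambda''(y_{x_2})\phi_\lambda''(y_{x_3})\,\Gamma_{x_4x_1},
$$
and we claim that its gradient is $\cO(d^{-2})$. If the index held fixed in the norm belongs to a derivative of $\Gamma$, we use $(J^3)_{x_1x_4}\le Cd^{-2}$. If it is $x_2$, we use
$$
J_{x_1x_2}(J^2)_{x_2x_4}\le Cd^{-2}\bigl(J_{x_1x_2}+1_{\{x_4=x_2\}}\bigr).
$$
The case of $x_3$ is symmetric.
\end{proof}

\section{Construction of the effective Curie--Weiss function}

We construct covariant maps $\Phi_j$, defined for all $y\in\R^\Lambda$ and all $\zeta\in\cK$, of the form
$$
\Phi_{-1}(y)=\phi_\lambda'(y),\qquad\Phi_j=\Phi_{-1}+\Omega+\Delta_0+\dots+\Delta_j .
$$
Let $f_j$ be the profile of $\Phi_j$. With $c_1:=1/(8\max_\cK\beta)$ we put
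$$
\cA_j:=\{\zeta\in\cK:\ \beta\sup f_j'<1+c_1t_j\},\qquad\ell_j:=4t_j/\kappa .
$$
Note that $\ell_{j+1}=\ell_j-4t_j$.

\begin{prop}\label{ind}
If $\kappa$ is small and $d$ is large, the maps can be chosen so that the following holds for $0\le j\le j_*$.
\begin{enumerate}
\item Up to derivatives of order $r+4$, we have $\Delta_0=\cO_{t_{-1}}(d^{-2})$, and $\Delta_j=\cO_{t_{j-1}}(p_{j-1})$ for $j\ge1$.
\item For $\zeta\in\cA_j$ and $\|h\|_\infty\le\ell_j$, we have $m_j=\cO_{t_j}(1)$ and $m_j(h)=\Phi_j(y_j(h))$.
\end{enumerate}
\end{prop}

\begin{proof}
Assertion (1) and \eqref{gain} imply that the norms of $\Delta_0,\dots,\Delta_j$ and of their first $r+4$ derivatives, for the weight $\omega_{t_j}(v)(1+v)^6$, have sum $o(1/d)$. Those of $\Omega$ are $O(1/d)$. In particular $\beta\sup f_j'$ is uniformly Lipschitz in $\zeta$. So there is a smooth function $\vartheta_j(\zeta)$, supported in $\cA_j$ and with derivatives bounded by $t_j^{-C}$, which equals $1$ where $\beta\sup f_j'\le1+c_1(1-\kappa/2)t_j$. Once (1) holds at step $j+1$, we have $f_{j+1}'-f_j'=o(t_j)$, and hence $\vartheta_j=1$ on $\cA_{j+1}$. The same applies to $j=-1$.

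For $j=0$, let $\Delta_0$ be $\vartheta_{-1}$ times the remainder in Proposition \ref{first}. Assume now that (1) and (2) hold up to $j<j_*$. Let $\zeta\in\cA_j$ and $t:=t_j$.

\smallskip
{\bf Step 1: the local field varies slowly.} Let $\|h\|_\infty\le\ell_j$ and $y=y_j(h)$. The values of $y$ lie in a fixed bounded interval, on which $f_j'>0$. Put $H(v):=v-\beta f_j(v)$ and $\rho:=\|\Phi_j(y)-f_j(y)\|_\infty$. By (2),
\begin{equation}\label{slow}
\|y-\beta Jf_j(y)\|_\infty\le C(t+\rho).
\end{equation}
Evaluating at a maximum and at a minimum of $y$, we get $H(\max y)\le C(t+\rho)$ and $H(\min y)\ge-C(t+\rho)$. Since $H'\ge-c_1t$, it follows that $\|H(y)\|_\infty\le C(t+\rho)$. The vector in \eqref{slow} equals $Dy+JH(y)$, and therefore
$$
\|Dy\|_\infty\le C(t+\rho).
$$
A priori $\rho=O(1/d)$, so that $\|H(y)\|_\infty=o(1)$. Every limit point of $H$ as $d\to\infty$ is a non-decreasing, unbounded analytic function $v-\beta\phi_\lambda'(v)$, and thus has only one zero. Hence $\osc y=o(1)$, uniformly. We apply Lemma \ref{taylor} to $\sum_i\Delta_i$, and its last assertion to $\Omega$. This gives $\rho\le o(1)(t+\|Dy\|_\infty)$, and so $\|Dy\|_\infty\le Ct$.

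\smallskip
{\bf Step 2: the covariance.} Let $\Pi:=\nabla\Phi_j(y)$ and $\Gamma:=\nabla^2W_j(h)$. By Step 1 and Lemma \ref{taylor},
$$
\|\Pi^Tu-f_j'(y)u\|\le o(1)\,\cN(u).
$$
Lemma \ref{kato} with $\pi=f_j'(y)$ now yields $\cN(u)\le2C_0\|(1-A_j\Pi^T)u\|$. Differentiating (2) gives $\Gamma=\Pi(1+A_j\Gamma)$. As $\Gamma$ is symmetric,
\begin{equation}\label{inv}
\Gamma=\Pi^T(1-A_j\Pi^T)^{-1},\qquad(1+A_j\Gamma)^{-1}=1-A_j\Pi .
\end{equation}
We conclude that
\begin{equation}\label{cov}
\|\Gamma\|_{\omega_t}\le K/t .
\end{equation}
The constant $K$ depends only on $C_0$ and $M$. In particular it does not depend on $\kappa$.

\smallskip
{\bf Step 3: higher derivatives.} We apply Lemma \ref{flow} to $B=B_j$ and
$$
F_0(\xi,h):=W_j(h+\chi_j(\xi)),\qquad\|h\|_\infty\le\ell_j-2t .
$$
By \eqref{cov}, $N_{2,0}(0)\le C(K+1)/t$. We now fix $\kappa\le1/(M+2)$ so small that Lemma \ref{cost} holds, that $N_{2,0}(s)\le2N_{2,0}(0)$, and that $I\le1$. By \eqref{rec} we have $F_1(0,h)=W_{j+1}(h)$.

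Let $n_{k,l}(j)$ be the norm of $\nabla^k\partial_\zeta^lW_j$ for $\omega_{t_j}$, on the domain in (2). The lemma and the chain rule bound $n_{k,l}(j+1)$ by $Cn_{k,l}(j)$ plus a fixed polynomial in $1/t_j$ and in finitely many $n_{k',l'}(j)$ with $l'<l$, or with $l'=l$ and $k'<k$. The $t_j$ decrease geometrically. Induction on $l$ and $k$ therefore gives $n_{k,l}(j+1)\le t_{j+1}^{-C}$, with $C$ independent of $j$. In the same way $\nabla F_s=\cO_t(1)$.

\smallskip
{\bf Step 4: the increment.} Define $\xi_s$ by $\dot\xi_s=-B_j\nabla_\xi F_s(\xi_s,h)$ and $\xi_1=0$. Since $I\le1$, we have $\xi_s=\cO_t(1)$ as a function of $(h,\zeta)$. By \eqref{pde} and \eqref{trace},
$$
\frac d{ds}\nabla F_s(\xi_s,h)=\tfrac12\Tr\bigl(B_j\nabla_\xi^2\nabla F_s\bigr)(\xi_s,h)=\cO_t(p_j).
$$
Moreover $\|\xi_0\|_\infty\le C\kappa t<t$, so the truncation is inactive at $\xi_0$. With $h_*:=h+\xi_0$, both $\nabla_\xi F_0$ and $\nabla_hF_0$ equal $m_j(h_*)$ at this point. Hence
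$$
m_{j+1}(h)=m_j(h_*)+\cO_t(p_j),\qquad\xi_0=B_jm_j(h_*)+\cO_t(p_j),
$$
and consequently $y_{j+1}(h)=y_j(h_*)+\cO_t(p_j)$.

By \eqref{inv}, the Jacobian of $y_j$ has an inverse of bounded norm. So the image of the cube $\|h\|_\infty<\ell_j$ under $y_j$ contains the $ct$-neighbourhood of $y_j(h_*)$. On this image $\Phi_j=m_j\circ y_j^{-1}$, and its derivatives of all orders are controlled by those of $W_j$. Thus no derivatives are lost in the induction, and
$$
g(h):=m_{j+1}(h)-\Phi_j(y_{j+1}(h))=\cO_t(p_j).
$$

It remains to write $g$ as a globally defined function of $y$. Choose a smooth odd function $\psi$ which is the identity on $[-\ell_{j+1},\ell_{j+1}]$, is bounded by $\ell_j-2t$, and has derivatives bounded by $t^{-C}$. Put $\tilde g(h):=\vartheta_j(\zeta)\,g(\psi(h))$. Then $A_{j+1}\tilde g$ is a contraction of $\R^\Lambda$, and we define
$$
\Delta_{j+1}:=\tilde g\circ(\mathrm{id}+A_{j+1}\tilde g)^{-1}\circ(\mathrm{id}-A_{j+1}\Phi_j).
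$$
This map is covariant and satisfies (1). Let $\zeta\in\cA_{j+1}$, $\|h\|_\infty\le\ell_{j+1}$ and $y=y_{j+1}(h)$. Then $y-A_{j+1}\Phi_j(y)=h+A_{j+1}\tilde g(h)$, so that $\Delta_{j+1}(y)=g(h)$. This proves (2).
\end{proof}

We let $L'$ tend to infinity through the factorials. Along a subsequence the profiles $f_{j_*}$ converge in $C^r$, locally uniformly. We call the limit $\phi_d'$ and set $\phi_d(0)=0$. It is within $C/d$ of $\phi_\lambda'$ in $C^r$. In the even case every map in the construction is odd, so $\phi_d$ is even. The next result shows that this one function describes all large tori.

\begin{prop}\label{tori}
Fix $\alpha$ and $\delta\in(0,1)$. Let $t=t_j\ge L^{-3}/2$ with $j\ge0$, and suppose that $\beta\sup\phi_d''\le1+c_1t/2$. Let $m$ be the mean spin of the model on $\Lambda_L$ in which $\beta J$ is replaced by $A(t)$, in a constant field $h$ with $|h|\le(M+2)t$. Then
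$$
\bigl|m-\phi_d'(h+(\beta-t)m)\bigr|\le\varepsilon:=n^{-1+\delta}+\min\bigl(t^\alpha,C_d\,t^{d/2-C}\bigr).
$$
\end{prop}

\begin{proof}
Take a large $L'$ in the subsequence. It is a multiple of $L$. The function $f_j-f_{j_*}$ and its derivative are bounded by $\Sigma:=\sum_{j\le i<j_*}p_it_i^{-C}=o(t)$. Since $\beta f_j'\le1/2$ outside a fixed interval, it follows that $\zeta\in\cA_j$.

On $\Lambda_L$ we start from the measure of Lemma \ref{dob}(2) with $b=b_0$. We perform the Gaussian convolution with covariance $A_0+b_0$, and then $j$ steps of \eqref{rec}. All costs are used up, so we arrive at the model in the statement. We compare each convolution with the corresponding one on $\Lambda_{L'}$, using Lemma \ref{compare}. The factors $e^{CI}$ have a product of at most $t^{-C}\le L^C$.

At a scale $t_i\ge L^{-2+\delta}$ we have $\omega_{t_i}(L/2)\ge\exp(cL^{\delta/4})$, so the new error is smaller than any power of $L$. At the remaining scales \eqref{gain}, applied on $\Lambda_L$, gives $\bar p\le C_d\,n^{-1+\delta/2}$. Together with Lemma \ref{dob}(2) this yields
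$$
|m-m_j(h)|\le C_d\,L^Cn^{-1+\delta/2}+\Sigma ,
$$
after increasing the exponent $C$ in $\Sigma$. Since $C$ does not depend on $d$, we have $L^C\le n^{\delta/4}$. By Proposition \ref{ind}, $m_j(h)=f_j(h+(\beta-t)m_j(h))$. We let $L'\to\infty$ and bound $\Sigma$ by \eqref{gain}.
\end{proof}

\section{Proof of the general case}

Let $t$, $\zeta$ and $L$ be as in Proposition \ref{tori}. We restore only the constant mode of $R_t$. Let $\nu_h$ be the probability measure on $\Lambda_L$ proportional to
$$
\exp\Bigl(\tfrac12\sigma\cdot A(t)\sigma+\frac t{2n}S_n^2+hS_n\Bigr)\varrho_\lambda^{\otimes\Lambda}(d\sigma).
$$
Put $T:=1/t-1/\beta$ and $\tilde G(s):=\min_{s'}\bigl(G_d(s')+(s-s')^2/2T\bigr)$. Our assumption on $\zeta$ implies $1+TG_d''\ge1/2$. So the minimizer $s'$ is unique and increasing in $s$, and $\tilde G'(s)=G_d'(s')$ is the unique solution $g$ of $g=G_d'(s-Tg)$.

\begin{lemma}\label{HS}
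Let $Z$ be an independent standard normal variable. Under $\nu_h$, the variable $Y:=S_n/n+h/t+Z/\sqrt{nt}$ has density proportional to $\exp(-n(\cG(s)-hs))$, where
$$
|\cG'(s)-\tilde G'(s)|\le C\varepsilon\qquad\text{for }|s|\le M+2 .
$$
\end{lemma}

\begin{proof}
Completing the square gives the density, with $\cG'(s)=t(s-m)$, where $m$ is the mean spin of Proposition \ref{tori} in the field $ts$. For $g=\cG'(s)$ we have $ts+(\beta-t)m=\beta(s-Tg)$. The proposition gives
$$
G_d'(s-Tg)=\beta(s-Tg-m)+O(\varepsilon)=g+O(\varepsilon).
$$
The claim follows, since $g\mapsto g-G_d'(s-Tg)$ has derivative at least $1/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\phi_\lambda^*$ be the Legendre transform of $\phi_\lambda$. By \cite[Theorem 1.1]{BC}, the function $\phi_\lambda^*(s)-\beta s^2/2-hs$ exceeds its minimum at $s=m(\beta,h)$ by at most $C/d$. This function dominates $\beta s^2/2-\phi_\lambda(\beta s+h)$ and has the same minimum. This proves \eqref{nearmin} with the error $C/d$. It also settles the case $\tau\ge ct_0$, in which $1/d\le C\tau^r$.

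Otherwise choose $t=t_j$ with $(2+2/c_1)\tau\le t\le C\tau$. If $\tau=0$, let $j$ be arbitrary. Take $\alpha=2r+1$. By convexity of the pressure it suffices to treat fields $|h|\le t$ at which the pressure is differentiable. Then $S_n/n\to m:=m(\beta,h)$ in probability.

Let $L$ be even and put $Q:=\frac12\sigma\cdot R_t\sigma-\frac t{2n}S_n^2$. Since $Q\ge0$, we have $dP_{L,\beta,h}/d\nu_h\le e^Q$. The infrared bound \cite{FSS} holds for every single-spin measure. It states that $\E|\sigma\cdot e|^2\le1/(\beta\hat D)$ for each normalized Fourier mode $e$ whose eigenvalue $\hat D$ under $D$ is non-zero. With \eqref{gain} it gives
$$
\limsup_{L\to\infty}\frac{\E Q}n\le\frac t{2\beta}\int_{\theta/t}^\infty(e^{-sD})_{00}\,ds<t^\alpha ,
$$
where the heat kernel is that of $\Z^d$. By Markov's inequality, for every $\eta>0$ and all large even $L$,
$$
\nu_h\bigl(|Y-m-h/t|\le\eta\bigr)\ge\tfrac13\,e^{-2nt^\alpha}.
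$$
A direct computation shows that, up to a constant independent of $v$,
$$
\tilde G(v+h/t)-h(v+h/t)=\min_{v'}\Bigl(G_{d,h}(v')+\frac{(v-v')^2}{2T}\Bigr).
$$
The minimizers of $G_{d,h}$ lie in $(-M-1,M+1)$. Lemma \ref{HS} therefore shows that at $v=m$ the right hand side is at most $\min G_{d,h}+Ct^\alpha$. So $m$ is within $Ct^{r}$ of a point $v'$ with $G_{d,h}(v')\le\min G_{d,h}+Ct^\alpha$. This proves \eqref{nearmin}; for $\tau=0$ we let $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{typek}]
Let $\cK$ be a box around $\zeta_0$ and let $r=4k$. By the rank condition and the inverse function theorem, there is $\zeta_c=(\beta_c,\lambda_c)=\zeta_0+O(1/d)$ at which $G_d''(0)=\dots=G_d^{(2k-2)}(0)=0$. Put
$$
\mu_d:=G_d^{(2k)}(0),\qquad b_d:=-\partial_\beta G_d''(0).
$$
At $\zeta_c$ we have
\begin{equation}\label{convex}
G_d''(s)>0\quad\text{for all }s\ne0 .
\end{equation}
Near the origin this follows from Taylor's formula, and elsewhere from \eqref{var}. From now on $d$ is fixed and $\lambda=\lambda_c$. By \eqref{convex}, $\tau\le C|\beta-\beta_c|+|h|$. Moreover
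\begin{equation}\label{landau}
G_d(s)=\frac{\mu_d}{(2k)!}\,s^{2k}\bigl(1+O(s^2)\bigr)-\frac{b_d}2(\beta-\beta_c)\,s^2\bigl(1+O(s^2+|\beta-\beta_c|)\bigr),
\end{equation}
and this expansion may be differentiated in $s$.

(1) At $\beta=\beta_c$ and $h=0$ we have $\tau=0$. Hence $m^*(\beta_c)=0$ by \eqref{nearmin}, and $m^*=0$ below $\beta_c$ by monotonicity. For $\beta\downarrow\beta_c$, put $s=x(\beta-\beta_c)^{1/(2k-2)}$ and divide \eqref{nearmin} by $(\beta-\beta_c)^{k/(k-1)}$. The error tends to zero. By \eqref{convex} and \eqref{landau}, the rescaled magnetization converges to the non-negative minimizer of $\mu_dx^{2k}/(2k)!-b_dx^2/2$. At $\beta_c$ we use $G_{d,h}(s)=G_d(s+h/\beta)-hs-h^2/2\beta$ and the scaling $s=xh^{1/(2k-1)}$. This leads in the same way to the minimizer of $\mu_dx^{2k}/(2k)!-x$.

(2) We may assume that $\delta<1/(2k)$. Choose $t=t_j\in[L^{-3}/2,L^{-3}]$. Since $\tau=O(n^{-1/2})$, Proposition \ref{tori} applies. We use it with $\delta/2$, so that $\varepsilon\le2n^{-1+\delta/2}$. All eigenvalues of $R_t$ on non-constant modes are at most $e^{-cL/d}$. Hence the total variation distance between $P_{L,\beta_n,0}$ and $\nu_0$ is exponentially small in $L$.

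Write $s=xn^{-1/2k}$. For $|x|\le\log n$ we have $G_d'=O(n^{-1+1/2k}\log^Cn)$, and thus $n|\tilde G-G_d|=O(L^3n^{-1+1/k}\log^Cn)$. By Lemma \ref{HS} and \eqref{landau}, in this range
$$
n\bigl(\cG(s)-\cG(0)\bigr)=\frac{\mu_d}{(2k)!}\,x^{2k}-\frac{b_d\gamma}2\,x^2+O\bigl(n^{-\frac1{2k}+\delta}\bigr).
$$
For $x\ge\log n$ the minimizer in the definition of $\tilde G$ satisfies $s'\ge\frac12n^{-1/2k}\log n$. By \eqref{convex} and \eqref{landau}, the $x$-derivative of $n\cG$ is then at least $1$, as long as $s\le M+2$. Also $\nu_0(|Y|>M+2)\le2e^{-nt}$. So $n^{1/2k}Y$ is within $O(n^{-1/2k+\delta})$ of $F_\gamma$ in total variation.

Finally, outside an event of probability $O(1/n)$, the variables $n^{1/2k}Y$ and $S_n/n^{1-1/2k}$ differ by at most $n^{1/2k-1/2}L^{3/2}\log n\le n^{-1/2k+\delta}$. Since $F_\gamma$ has a bounded density, \eqref{BE} follows.
\end{proof}

\section{Examples}

\begin{example}[The Blume--Capel model]
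The three-state measures of Theorem \ref{BCthm} form a family $\varrho_\lambda$ with $V_1(x)=x^2$. With $u=(1-a)/a$ we have
$$
\phi''(y)=\frac{u\cosh y+u^2}{(1+u\cosh y)^2},\qquad\phi''(0)=1-a,\qquad\phi^{(4)}(0)=(1-a)(3a-2).
$$
Condition \eqref{var} holds for $a\le2/3$. At $a=2/3$ we have $\phi^{(6)}(0)=-2/9$.
\end{example}

\begin{proof}[Proof of Theorem \ref{BCthm}]
We apply Theorem \ref{main} with $r=12$, $a\in[a_0,a_1]$ and $\beta\in[1/2,2/(1-a_1)]$. The equation $\beta\phi_d''(0)=1$ defines a curve $\beta_0(a)$ which is $C^1$-close to $1/(1-a)$. Along it, $\phi_d^{(4)}(0)$ is within $O(1/d)$ of $(1-a)(3a-2)$ in $C^1$. It therefore has exactly one zero $a_{\rm tri}=2/3+O(1/d)$, and this zero is simple.

Let $a\le a_{\rm tri}$ and $\beta=\beta_0(a)$. If $a$ is close to $2/3$, then $G_d^{(4)}(0)\ge0$ and $G_d^{(6)}\ge c$ in a fixed neighbourhood of the origin. Otherwise $G_d^{(4)}\ge c$ in such a neighbourhood. Together with \eqref{var} this gives \eqref{convex}. The type is $2$ for $a<a_{\rm tri}$ and $3$ for $a=a_{\rm tri}$. The rest of the proof of Theorem \ref{typek} applies without change and gives (1) and (2).

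Now let $\eta:=a-a_{\rm tri}>0$, and write $G_d(s)=g(s^2)$. Suppose first that $\eta$ is smaller than a small constant $\eta_0$. Consider $\beta\in[\beta_0(a)-C_1\eta^2,\beta_0(a)]$, where $C_1$ is a large constant. Up to constant factors, $g'(0)$ equals $\beta_0(a)-\beta$, the value $g''(0)$ equals $-\eta$, and $g'''$ equals $1$ near the origin. Also $G_d''>0$ outside a small fixed neighbourhood of the origin. Hence $\tau\le C\eta^2$, and the error in \eqref{nearmin} is $O(\eta^{24})$.

With $v_0=c\eta$ we have $g''\le-c\eta$ on $[0,3v_0]$. By concavity, $g\ge\min g+c\eta^3$ on $[v_0,2v_0]$, and so $m^*(\beta)^2\notin[v_0,2v_0]$. At the left end of our range of $\beta$ we have $g'\ge\eta^2$ on $[0,1]$, and hence $(m^*)^2<v_0$. At the right end $g'(0)=0$, so that $g\ge g(3v_0)+c\eta^3$ on $[0,2v_0]$, and hence $(m^*)^2>2v_0$. The monotone function $m^*$ must therefore jump over $[\sqrt{v_0},\sqrt{2v_0}]$.

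If $\eta\ge\eta_0$, then $g''\le-c$ on a fixed interval $[0,3v_0]$ for all $\beta\in[1/2,\beta_0(a)]$. We repeat the argument with the error $C/d$. At $\beta=1/2$ the function $G_d$ is strictly convex, so $m^*(1/2)=0$.
\end{proof}

\begin{example}[Every type occurs]\label{all}
Let $k\ge2$, let $H_j$ be the monic Hermite polynomials, and put $U=H_{2k}+\sum_{i=1}^{k-1}u_iH_{2i}$ with $|u_i|\le1$. For small $\eta>0$, let $\varrho$ have density proportional to $\exp(-x^2/2-\eta U(x))$ on $[-1/\eta,1/\eta]$. Since $\E H_j(y+Z)=y^j$ for a standard normal $Z$,
$$
\frac{\phi(y)-y^2/2}\eta\longrightarrow-y^{2k}-\sum_iu_iy^{2i}\qquad(\eta\to0),
$$
locally uniformly with all derivatives in $(y,u)$. We can therefore choose $u=u(\eta)\to0$ so that $\phi''(0)=1$ and the origin has type $k$. Then \eqref{var} holds for $0<|y|\le y_0$, for any fixed $y_0$ and all small $\eta$.

For larger $|y|$ we use the Brascamp--Lieb inequality \cite{BL}. It bounds $\phi''(y)$ by the mean of $1/(1+\eta U'')$ under the tilted measure. We have $U''\ge-C$ everywhere and $U''\ge1$ outside a fixed interval. If $y_0$ is large, this interval has small tilted probability for all $|y|\ge y_0$, and so $\phi''(y)<1$.

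Finally let $V_i(x)=x^{2i}$ for $1\le i<k$. The Jacobian of the moments of orders $2,\dots,2k-2$ with respect to $\lambda$ is the covariance matrix of the $V_i$, which is invertible. The cumulants are triangular functions of the moments, so the rank condition holds. Thus each of the laws $\exp(-\mu x^{2k}/(2k)!)$ is, up to scale, the limit law of a nearest-neighbour ferromagnet with bounded spins.
\end{example}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{taylor}]
For a unit vector $e$ let $\nabla_eu(x):=u(x+e)-u(x)$. The walk generated by $-D$ makes a Poisson number $N_e$ of steps $e$ up to time $s$, with mean $s/2d$. Applying $\nabla_e$ to $e^{-sD}$ inserts the factor $2dN_e/s-1$ in the expectation. By the Cauchy--Schwarz inequality and \eqref{super}, the operator norm of $\nabla_ee^{-sD}$ is at most $\sqrt{2d/s}\;e^{C\theta ts}$. For three differences it is at most $C\min(1,(d/s)^{3/2})e^{C\theta ts}$. From $u=\int_0^\infty e^{-s(D+t)}(D+t)u\,ds$ we get
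\begin{equation}\label{grad}
\|\nabla_eu\|\le C\sqrt{d/t}\;\cN(u),\qquad\|\nabla_e\nabla_{e'}\nabla_{e''}u\|\le Cd\,\cN(u).
\end{equation}
The same bounds hold in the supremum norm, for every $t>0$. Optimizing the first one over $t$ gives
\begin{equation}\label{grady}
\gamma^2\le Cd\,\osc y\;\|Dy\|_\infty,\qquad\text{where }\gamma:=\max_e\|\nabla_ey\|_\infty .
\end{equation}

Let $S_v$ be the average of the translations by the images of $v$ under reflections and permutations. The translation by $v$ is a product of $|v|_1\le|v|^2$ factors $1+\nabla_e$, taken along a shortest path. We expand it up to a remainder consisting of at most $|v|^6$ translated third differences. The average of $\nabla_e$ is $-D$. We have $\nabla_e+\nabla_{-e}=-\nabla_e\nabla_{-e}$. So the average of $\nabla_e\nabla_{e'}$ for $e\perp e'$ is an average of fourth differences, and the average of $\nabla_e^2$ is $-2D$ plus such a term. By \eqref{grad},
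\begin{equation}\label{orbit}
\begin{aligned}
\|(S_v-1)u\|&\le Cd\,|v|^6\omega_t(|v|)\,\cN(u),\\
\|(S_v-1)y\|_\infty&\le Cd\,|v|^6\,(t+\|Dy\|_\infty).
\end{aligned}
\end{equation}
For $|v|=1$ we have $S_v=J$, and the factor $d$ is not needed.

Expand $\Phi_x(y)$ around the constant field $y_x$. The remainder after the linear term is at most $C\eta\gamma^2$. By covariance, the linear term is a combination of the $((S_v-1)y)_x$. The first assertion follows from \eqref{grady} and \eqref{orbit}.

For the second assertion we expand in the same way:
$$
\partial_z\Phi_x(y)=k_1(y_x;z-x)+\sum_{z'}k_2(y_x;z-x,z'-x)(y_{z'}-y_x)+\rho_{xz}.
$$
Here $\sum_z|\rho_{xz}|\omega_t(|x-z|)\le C\eta\gamma^2$, so that $\|\rho^Tu\|\le C\eta\gamma^2\|u\|$. The kernels $k_1$ and $k_2$ depend on one real variable, which ranges over a bounded interval. By the fundamental theorem of calculus, $k_1$, $k_1'$, $k_1''$, $k_2$ and $k_2'$ have entrywise norm at most $C\eta$. We may therefore move the base point from $y_x$ to $y_z$. Up to an error of norm $C\eta\gamma^2\|u\|$, the $z$-th coordinate of $\nabla\Phi(y)^Tu$ is
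\begin{multline*}
\sum_xk_1(y_z;z-x)u_x\\
+\sum_x\Bigl(k_1'(y_z;z-x)(y_x-y_z)+\sum_{z'}k_2(y_z;z-x,z'-x)(y_{z'}-y_x)\Bigr)u_x .
\end{multline*}
The first sum is $f'(y_z)u_z$ plus a combination of the $((S_v-1)u)_z$. In the second sum we replace $u_x$ by $u_z$, with an error of norm $C\eta\gamma\max_e\|\nabla_eu\|$. It then becomes $u_z$ times a combination of the $((S_v-1)y)_z$. Now \eqref{grad}--\eqref{orbit} give the claim.

In the nearest-neighbour case only $|v|\le1$ occurs in these combinations, and the errors containing $\gamma$ carry a factor $\sqrt{\osc y}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{dob}]
(1) By Lemma \ref{cost}, the derivatives of $d^2E$ have entrywise norm at most $1$. We introduce an additional parameter $\eta\in[0,d^{-2}]$ and put
$$
H(\sigma):=-\eta\,d^2E(\sigma)+\sum_x\Bigl(h_x\sigma_x-\frac b2\sigma_x^2+\sum_i\lambda_iV_i(\sigma_x)\Bigr).
$$
For $\eta=0$ the measure $e^H\varrho^{\otimes\Lambda}$ is a product measure. It therefore suffices to bound the norms of all derivatives of its mean in $(h,\lambda,\eta)$ by $C$, and to integrate in $\eta$.

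Let $T_x$ be the operator which resamples $\sigma_x$ from its conditional law. It acts on smooth functions on $[-M,M]^\Lambda$. Put $f_s:=\exp(s\sum_x(T_x-1))\sigma_{x_0}$, so that $f_s\to m_{x_0}$ as $s\to\infty$.

Consider a list $Z$ of derivatives. Let $i$ of them be spin derivatives, at distinct sites forming a set $S$, and let the other $l$ be derivatives in $(h,\lambda,\eta)$. For $x\in S$ we have $\partial_ZT_xf=0$. For $x\notin S$, the difference $\partial_ZT_xf-T_x\partial_Zf$ is a sum of conditional joint cumulants of $\partial_{Z_0}f,\partial_{Z_1}H,\dots,\partial_{Z_q}H$. The sum runs over partitions of $Z$ with $q\ge1$, in which only $Z_0$ may be empty. Each cumulant is bounded by
$$
C\,\|\partial_{\sigma_x}\partial_{Z_0}f\|_\infty\prod_{a=1}^q\|\partial_{\sigma_x}\partial_{Z_a}H\|_\infty .
$$

Let $u_{i,l}(s)$ be the sum of $\|\partial_Zf_s\|_\infty e^{\sqrt v}$ over all such lists, where $v$ is the diameter of the set formed by $x_0$ and the sites of $Z$. The operator $\sum_{x\notin S}(T_x-1)$ generates contractions in the supremum norm. Hence, in integrated form,
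$$
\dot u_{i,l}\le-i\,(1-Cd^{-2})\,u_{i,l}+C\sum u_{i',l'} .
$$
The sum runs over the pairs with $i'\ge1$ and either $l'=l$, $i'<i$, or $l'<l$, $i'\le i+1$. Induction on $l$ and $i$ gives $u_{i,l}(s)\le Ce^{-s/2}$ for $i\ge1$, and $u_{0,l}(s)\le C$. We let $s\to\infty$. As the tensors $\nabla_h^km$ are symmetric, this proves (1).

(2) Identify $\Lambda_L$ with the box of side $L$ centred at $x_0$ in $\Lambda_{L'}$, and extend its configurations by zero. Let $\bar\E$ and $\bar T_x$ denote the expectation and the resampling operators on $\Lambda_L$. Then
$$
m_{x_0}-\bar m_{x_0}=\int_0^\infty\sum_x\bar\E\,(T_x-1)f_s\,ds .
$$
By the bound on $u_{1,0}$, the sites with $|x-x_0|>L/4$ contribute at most $Ce^{-c\sqrt L}$. At the other sites we may replace $T_x-1$ by $T_x-\bar T_x$. It remains to compare the $\sigma_x$-derivatives of the costs on the two tori.

By Lemma \ref{cost}, we may pass from the extension by zero to the periodic extension with an error $Ce^{-c\sqrt L}$. For $i<j$ with $t_i\ge L^{-1/2}$, Lemma \ref{compare} with the weight $e^{t_iv}$ shows that the two versions of $\nabla E_i$ differ by at most $L^Ce^{-\sqrt L/2}$. For $i<j$ with $t_i<L^{-1/2}$, both are at most $e^{-1/t_i}$. The costs with $i\ge j$ occur only on $\Lambda_{L'}$, and their gradients are at most $p_i$. Summing these errors proves (2).
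\end{proof}

\end{document}
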